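# Geodesic connectedness of GRW spacetimes and the lengths of geodesics in the fibre

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flores and Sánchez characterized geodesic connectedness of generalized Robertson–Walker spacetimes whose fibre is strongly convex, a hypothesis that excludes every closed fibre. We show that for a complete non-contractible fibre the answer is a single inequality, $\operatorname{diam}F\le\Delta(f)$. Exceptions occur only for isochronous warping functions, and then only for countably many rescalings of the fibre. When $\Delta(f)=\infty$ we give an exact criterion for arbitrary fibres. To count connecting geodesics, we prove that on a closed Riemannian $n$-manifold of diameter $d$, the lengths of the geodesics between two points have gaps at most $2nd$.

## 1. Results

Let $(F,g)$ be a connected Riemannian manifold of dimension $n\ge1$, and let $f>0$ be smooth on an open interval $I$. Put
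$$M=(I\times F,\,-d\tau^2+f^2g).$$
Write $\Lambda(x,y)$ for the set of lengths of geodesics of $F$ from $x$ to $y$.

### 1.1 Previous results

To my knowledge, the sharpest results on geodesic connectedness of $M$ are those of Flores and Sánchez [FS, Theorems 1–3].

- If any two points of $F$ are joined by a minimizing geodesic, then either of their integral conditions (C) and (R) is sufficient.
- "(C) or (R)" is also necessary if $F$ is *strongly convex*, meaning that this geodesic is the only one joining the two points.
- If $F$ is complete and non-contractible, any two points of $M$ are joined by infinitely many geodesics under a stronger hypothesis: their condition (A), or (B) with $d_a,d_b$ infinite.

Sufficient conditions for multiwarped spacetimes are in [FS2], and variational results are surveyed in [CS]. Quotients of de Sitter space were treated in [CM].

For closed $F$ of diameter $d$, Serre [Se] proved that any two points are joined by infinitely many geodesics. Schwarz [Sc] found $k$ of them of length at most $C(F,g)\,k$. Nabutovsky and Rotman [NR1] raised the problem of a bound linear in $kd$, and proved the bound $4nk^2d$ in [NR2]. Linear bounds are known on surfaces and under additional geometric hypotheses; see [BCRS]. Rotman [R] found a nontrivial geodesic loop of length at most $2nd$ at each point.

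### 1.2 Invariants of the warping function

The coordinate $u=\int f^{-2}d\tau$ maps $I$ onto an interval $J=(\alpha,\beta)$. Put
$$W(u)=-f^{-2},\qquad T_E(v,v')=\int_v^{v'}\frac{du}{\sqrt{E-W(u)}}.$$
We state definitions at the end $\beta$. Those at $\alpha$ follow by reflection.

The end $\beta$ is **expanding** if $W'>0$ near $\beta$. In that case let $h=W(\beta-)\le0$. For $E<h$ close to $h$, let $z_+(E)$ be the point near $\beta$ where $W=E$, and put
$$p_\beta=\lim_{c\to\beta}\ \sup_{W(c)<E<h}2T_E(c,z_+(E))\in[0,\infty].$$
The supremum is nonincreasing in $c$. When (A) fails at this end, $p_\beta$ is the number $2d_b$ of [FS].

An expanding end $\beta$ is **dominant** if $\sup_{(\alpha,c]}W<h$ for every $c\in J$. At most one end is dominant. Define
$$\Delta(f)=\begin{cases}p_\omega&\text{if the end }\omega\in\{\alpha,\beta\}\text{ is dominant},\\ \infty&\text{if neither end is dominant.}\end{cases}$$
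For example, $\Delta(f)=\infty$ if $f$ attains its maximum, or has the same upper limit at both ends.

If $\beta$ is expanding and not dominant, there is a last point $z_-(E)<z_+(E)$ where $W=E$. Put
$$P(E)=2T_E(z_-(E),z_+(E))\in(0,\infty].$$
Such an end is **isochronous** if $P(E)$ is a finite constant $P$ for $E$ near $h$. If, in addition, $W<h$ on all of $J$, we say that $f$ is of **de Sitter type**.

### 1.3 New results

**Theorem 1.** Let $F$ be complete and non-contractible, for example closed.

(a) If $M$ is geodesically connected, then $\operatorname{diam}F\le\Delta(f)$.

(b) The converse holds if $f$ has no isochronous end. It also holds if $\Delta(f)=\infty$ and $f$ is not of de Sitter type.

(c) For every $f$, and all but countably many $\lambda>0$, the spacetime with fibre $(F,\lambda^2g)$ is geodesically connected if and only if $\lambda\operatorname{diam}F\le\Delta(f)$.

Part (a) holds for every fibre, and its argument is implicit in [FS]. The new content is in (b) and (c).

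To treat arbitrary fibres, suppose that $\beta$ is expanding and not dominant, that $p_\beta<\infty$, and that $W<h$ on $[u_0,\beta)$. For $u_1\ge u_0$ near $\beta$, put
$$\begin{gathered}A(E)=T_E(u_0,z_+(E)),\qquad B(E)=T_E(u_1,z_+(E)),\\ t_0=A,\qquad t_{2k-1}=kP-A,\qquad t_{2k}=kP+A\quad(k\ge1).\end{gathered}\tag{1}$$
By Fatou's lemma, $\theta(u)=T_h(u,\beta)$ is finite for $u\ge u_0$. The numbers
$$r_j^-=\liminf_{E\uparrow h}(t_j-B)+\theta(u_1),\qquad r_j^+=\limsup_{E\uparrow h}(t_j+B)-\theta(u_1)$$
do not depend on $u_1$, and $r_j^-\le r_j^+$ by Fatou's lemma again. For $E\in\mathcal E:=W(J)\cap[h,\infty)$, let $z_-(E)$ be the last point of $J$ where $W=E$. With $\inf\emptyset=\infty$, put
$$\kappa=\inf_{E\in\mathcal E}\big(T_E(z_-(E),u_0)+T_E(z_-(E),\beta)\big),$$
$$\Sigma_\beta(u_0)=\mathbb R\cap\Big([0,r_0^+]\cup\bigcup_{j\ge1}[r_j^-,r_j^+]\cup[\kappa,\infty]\Big).$$
We call these sets, and their analogues at $\alpha$, the **limit sets** of $f$. They adapt the quantities in (C) and (R). A partial criterion using $\Lambda(x,y)$ appears in the discussion in [FS, §4].

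**Theorem 2.** Let $\Delta(f)=\infty$, and let $F$ be arbitrary. Then $M$ is geodesically connected if and only if, for all $x\ne y$, the set $\Lambda=\Lambda(x,y)$ is nonempty and satisfies the following.

(a) If $f$ is not of de Sitter type: $\Lambda$ is unbounded, or $\overline\Lambda$ meets every limit set.

(b) If $f$ is of de Sitter type: the closure of $\pm\Lambda+P\mathbb Z$ contains $(0,\min\{\inf\Lambda,P/2\})$.

**Theorem 3.** Let $F$ be closed, of dimension $n$ and diameter $d$. For all $x,y\in F$ and $L\ge0$, some geodesic from $x$ to $y$ has length in $(L,L+2nd]$.

Consequently, $x$ and $y$ are joined by $k$ geodesics of distinct lengths at most $\operatorname{dist}(x,y)+2n(k-1)d$, counting the constant geodesic if $x=y$. This replaces $4nk^2d$ by a curvature-free bound linear in $k$.

**Corollary 4.** Let $F$ be complete and non-contractible. Suppose that $\Delta(f)=\infty$ and $f$ is not of de Sitter type. Then any two points of $M$ are joined by infinitely many spacelike geodesics. If $F$ is closed, at least $L/(2nd)-O(1)$ of them project to curves of length at most $L$ in $F$.

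**Scope.** For complete fibres, Theorems 1 and 2 give a necessary and sufficient condition unless $f$ has an isochronous end and $0<\Delta(f)<\infty$. In that case Theorem 1 decides all but countably many scales. For the remaining scales we have only the exact pair-by-pair description in §2.

**Examples.**

1. Let $f=1+\tau^2$ on $\mathbb R$. Then $\Delta(f)=\infty$, and Lemma 7 below shows that neither end is isochronous. So $M$ is geodesically connected for *every* complete non-contractible fibre. However, $\int f^{-1}<\infty$ and $p_\alpha=p_\beta=0$, so (C) and (R) fail for every fibre.

2. Let $f=\cosh\tau$ on $\mathbb R$. Then $W=u^2-1$ on $(-1,1)$, and $f$ is of de Sitter type with $P=2\pi$. On a round sphere of radius $\lambda$, the lengths are the positive numbers in $\pm\operatorname{dist}(x,y)+2\pi\lambda\mathbb Z$. By Theorem 2(b), $M$ is geodesically connected exactly when $\lambda$ is irrational. Thus the exceptional set in Theorem 1(c) can be infinite, and even dense.

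## 2. Transit times

Consider a geodesic of $M$ with nonconstant projection to $F$. By the warped product equations [FS, §2], this projection is a pregeodesic. Its arclength $r$ and a suitable affine parameter satisfy $\dot r=f^{-2}$ and $\ddot\tau=-f'/f^3$. Conversely, these equations lift any unit speed geodesic of $F$ to a geodesic of $M$.

Since $du/dr=\dot\tau$ and $W'=2f'/f$, the equations become
$$\frac{d^2u}{dr^2}=-\tfrac12W'(u),\qquad E=\Big(\frac{du}{dr}\Big)^2+W(u)=\text{const}.\tag{2}$$
The geodesic is spacelike exactly when $E<0$.

Let $S(u_0,u_1)$ be the set of $L>0$ for which (2) has a solution $[0,L]\to J$ from $u_0$ to $u_1$. This set is symmetric in $u_0,u_1$. Points over the same $x\in F$ are joined by a vertical geodesic. Hence
$$M\text{ is geodesically connected}\iff \Lambda(x,y)\cap S(u_0,u_1)\ne\emptyset\ \text{ for all }x\ne y,\ u_0\le u_1.\tag{3}$$

We use three elementary facts.

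- At an endpoint $z\in J$ with $W(z)=E$, the integral $T_E$ converges exactly when $W'(z)\ne0$. A solution moving towards $z$ turns there in that case, and never reaches $z$ otherwise.
- The integrals are continuous in $E$ while their turning points are noncritical. To see this, rescale the interval and factor $W(z)-W(u)$ by $z-u$.
- The integrals are lower semicontinuous, by Fatou's lemma.

Call $u_0\le u_1$ a **right pair** if $W'>0$ on $[u_1,\beta)$, and $W\le W(u_1)$ on $[u_0,u_1]$ with equality at no critical point. Left pairs are defined by reflection.

**Lemma 5.** If a pair is neither right nor left, then $S(u_0,u_1)=(0,\infty)$.

*Proof.* Let $m=\max_{[u_0,u_1]}W$. Monotone solutions with $E>m$ realize all times in $(0,T_m(u_0,u_1))$. If $m$ is attained at a critical point, then either this interval is $(0,\infty)$, or $u_0=u_1$ and there is a constant solution.

Otherwise, after reflection, $m=W(u_1)$ and $W'(u_1)>0$. As the pair is not right, $W'$ has a first zero $z_*>u_1$. The solution turning once at $z\in[u_1,z_*)$ has transit time
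$$T_{W(z)}(u_0,z)+T_{W(z)}(u_1,z).$$
This is continuous in $z$, starts at $T_m(u_0,u_1)$, and tends to $\infty$ as $z\to z_*$. ∎

Now fix a right pair, and write $S=S(u_0,u_1)$ and $m=W(u_1)$. The functions $z_+,A,B$ are defined, finite and continuous on $[m,h)$, with $B(m)=0$.

If $\beta$ is not dominant, then $\sup_{(\alpha,u_0]}W\ge h$. So $z_-$, $P$ and all the $t_j$ in (1) are defined on $[m,h)$. The facts above show that $P$ is continuous into $(0,\infty]$. The same holds for
$$R(E)=T_E(z_-(E),u_0)+T_E(z_-(E),u_1),\qquad E\in\mathcal E.$$
Each set
$$I_j=\{t_j(E)\pm B(E):m\le E<h\}$$
is an interval in $[0,\infty]$, because its two branches meet at $E=m$. For non-dominant $\beta$ we have
$$S=(0,\infty)\cap\Big((0,A(m)]\cup\bigcup_{j\ge0}I_j\cup R(\mathcal E)\Big).\tag{4}$$

Indeed, a connecting solution has $E\ge m$. If $E<h$, the solutions starting at $u_0$ reach $z_+(E)$ at the times $t_j(E)$. They pass through $u_1$ a time $B(E)$ before and after these. If $E\ge h$, the solution is monotone or turns once, at $z_-(E)$. Finally, the monotone solutions with $E>m$ realize exactly $(0,A(m))$.

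Whether or not $\beta$ is dominant, the solutions with no turn on the left give
$$S\supset(0,\sup(A+B)).\tag{5}$$

**Lemma 6.** For a right pair:

(a) $S$ contains every real $L$ with $0<L\le p_\beta$.

(b) If $\beta$ is not dominant, then either $S$ contains a half-line, or $\beta$ is isochronous and $S\supset\bigcup_{k\ge0}(K+kP)$ for some nonempty open interval $K$.

(c) If $\Delta(f)=\infty$ and $\mathcal E\neq\emptyset$, then $S\supset(\inf R,\infty)$.

(d) If $\Delta(f)=\infty$ and $f$ is not of de Sitter type, then $S$ contains a half-line.

*Proof.* (a) For $c>u_1$,
$$\sup(A+B)\ge\limsup_{E\uparrow h}2B=2T_h(u_1,c)+\limsup_{E\uparrow h}2T_E(c,z_+(E))\ge2T_h(u_1,c)+p_\beta.$$
Now apply (5).

(b) By Sard's theorem, $P$ is finite somewhere. If $P$ is nonconstant on $[m,h)$, it takes finite values $P_1<P_2$. Then $I_{2k}\supset[kP_1+C,kP_2]$, with $C$ independent of $k$. These intervals cover a half-line. If $P$ is constant, take $K=\operatorname{int}I_0$.

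(c) Since $R(\mathcal E)$ is an interval, it suffices to show $\sup R=\infty$. This is clear if some $z_-(E)$, $E\in\mathcal E$, is critical.

Otherwise $\sup W$ is not attained, and $z_-(E)$ decreases continuously to $\alpha$ as $E\uparrow\sup W$. Hence $W'<0$ on $(\alpha,z_-(h)]$, and $\alpha$ is dominant. So $p_\alpha=\Delta(f)=\infty$, which makes $R$ unbounded.

(d) If $\beta$ is dominant, use (a). Otherwise, by (b), we may assume that $\beta$ is isochronous. Since $f$ is not of de Sitter type, $h\in\mathcal E$. Fatou's lemma gives $R(h)\le2T_h(z_-(h),\beta)\le P<\infty$. Now apply (c). ∎

**Lemma 7.** If $\beta$ is isochronous, then $W'=2f'/f$ is bounded below by a positive constant near $\beta$. If also $W<h$ on $J$, then $\alpha$ is isochronous, with the same $h$ and $P$.

*Proof.* We use the classical Abel inversion. Choose $E_0$ so that $P$ is constant on $[E_0,h)$. There the turning points are noncritical, so they are smooth in $E$, with $z_-'<0<z_+'$. Put $w=z_+-z_-$ and $G(E)=T_E(z_-(E_0),z_+(E_0))$. Then
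$$P/2=G(E)+\int_{E_0}^E\frac{w'(e)}{\sqrt{E-e}}\,de.$$
Integrating against $(s-E)^{-1/2}$ gives
$$\pi\big(w(s)-w(E_0)\big)=\int_{E_0}^s\frac{P/2-G(E)}{\sqrt{s-E}}\,dE\qquad(E_0<s<h).$$
The function $G$ is continuous on $[E_0,\infty)$ and smooth on $(E_0,\infty)$. Thus the right side is smooth for all $s>E_0$, including $s=h$. So $1/W'(z_+)=z_+'\le w'$ is bounded near $h$.

If $W<h$ on $J$, then $z_-(E)\to\alpha$ as $E\uparrow h$. The same oscillations show that $\alpha$ is isochronous. ∎

## 3. Proof of Theorem 2

By (3), we must decide when a nonempty set $\Lambda\subset(0,\infty)$ meets every $S(u_0,u_1)$. By Lemmas 5 and 6(a), and reflection, only right pairs with $p_\beta<\infty$ matter. For these, $\beta$ is not dominant, because $\Delta(f)=\infty$. Formulas (4) and (5) show that $S$ contains
$$\big(0,r_0^++\theta(u_1)\big)\quad\text{and}\quad\big(r_j^--\theta(u_1),\,r_j^++\theta(u_1)\big)\quad(j\ge1).\tag{6}$$

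**(a)** An unbounded $\Lambda$ meets every $S$, by Lemma 6(d). Suppose that $\Lambda$ is bounded.

If $\kappa<\infty$, then $\inf R\le\kappa-T_0(u_1,\beta)<\kappa$, since the energies in $\mathcal E$ are negative. By (6) and Lemma 6(c), $S$ contains all positive numbers in an open neighbourhood of $\Sigma_\beta(u_0)$. This proves sufficiency.

Conversely, suppose that the compact set $\overline\Lambda$ misses $\Sigma_\beta(u_0)$. The pair $(u_0,u_1)$ is right for $u_1$ near $\beta$. Fix $v>u_0$ near $\beta$. For $u_1>v$ we have $B\le T_E(v,z_+(E))$, and the energies defining $I_j$ lie in $[W(u_1),h)$. Hence
$$\liminf_{u_1\to\beta}\inf I_j\ge r_j^--\theta(v),\qquad\limsup_{u_1\to\beta}\sup I_j\le r_j^++\theta(v).$$
Here $\theta(v)$ can be taken arbitrarily small. We also have $A(m)\in I_0$ and $\inf R\ge\kappa-\theta(u_1)$. Finally, for $j\in\{2k-1,2k\}$,
$$\inf I_j\ge2(k-1)T_h(u_0,v).$$
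So only finitely many $I_j$ can meet $\overline\Lambda$, uniformly in $u_1$. By (4), $S$ misses $\Lambda$ when $u_1$ is close to $\beta$.

**(b)** By Lemma 7, the two ends play symmetric roles. That lemma also gives, for $c$ near $\beta$,
$$T_E(c,z_+(E))\le C\sqrt{h-W(c)}\qquad(W(c)<E<h),\tag{7}$$
and similarly at $\alpha$. Hence $A\to\theta(u_0)$ and $B\to\theta(u_1)$ as $E\uparrow h$, and $T_h(\alpha,\beta)=P/2$. In particular, $\theta$ is a decreasing bijection $J\to(0,P/2)$.

Write $\theta_i=\theta(u_i)$. By (6), $S$ contains every positive number at distance less than $\theta_1$ from
$$\Gamma=(0,\theta_0]\cup(\pm\theta_0+P\mathbb Z).$$
The stated condition implies $\operatorname{dist}(\Lambda,\Gamma)=0$: either $\inf\Lambda\le\theta_0$, or $\theta_0\in\overline{\pm\Lambda+P\mathbb Z}$. So the condition is sufficient.

If it fails, choose $u_0$ with $\delta=\operatorname{dist}(\Lambda,\Gamma)>0$. For $u_1$ near $\beta$, the period is constant on $[m,h)$, and (7) gives $|A-\theta_0|+B<\delta$ there. Since $\mathcal E=\emptyset$, formula (4) gives $S\cap\Lambda=\emptyset$. ∎

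## 4. Non-contractible fibres

### 4.1 Morse theory

On a complete Riemannian manifold, $\Lambda(x,y)$ is closed. Give the space of piecewise smooth paths the metric of [Mi, §16]. Let $\Omega_t(x,y)$ consist of the paths from $x$ to $y$ with length $\ell<t$. We use two standard facts.

**(M1)** For fixed $t$, the homology of $\Omega_t(x,y)$ vanishes in all large degrees.

**(M2)** If $0<s\le t$ and $\Lambda(x,y)\cap[s,t]=\emptyset$, then the inclusion $\Omega_s(x,y)\subset\Omega_t(x,y)$ is a homology isomorphism.

For sublevels of the energy, these follow from [Mi, Theorems 3.1 and 16.2]. They transfer to length because $\{\text{energy}<t^2\}\subset\Omega_t$ is a weak equivalence.

To see this, deform a compact family in $\Omega_t$ to broken geodesics as in [Mi, §16]. This increases neither length nor energy. If the segments have lengths $\ell_i$, change their durations linearly until they are proportional to $\ell_i+\eta$. For small $\eta>0$, the final energy is less than $t^2$. Energy is convex in the durations, so paths with energy less than $t^2$ keep that property throughout.

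### 4.2 Lengths that vary continuously with the endpoints

The next lemma refines Serre's top-degree argument. For spaces of finite type it is related to the depth theorem of [FHLT]. We need it without a finite type assumption.

**Lemma 8.** Let $X$ be a simply connected, non-contractible manifold. For some field $\Bbbk$, the Pontryagin algebra $H=H_*(\Omega X;\Bbbk)$ has a finitely generated, infinite-dimensional subalgebra.

*Proof.* Choose $\Bbbk$ with $\widetilde H_*(X;\Bbbk)\ne0$. Let $\zeta\ne0$ be a class of the top degree $\nu>0$.

Suppose that the conclusion fails. Every finite subset of $H$ lies in a finite-dimensional graded subcoalgebra, and hence in a finite-dimensional Hopf subalgebra $H'$. A finite-dimensional connected Hopf algebra satisfies Poincaré duality [Ma, Chapter 12]. Thus, for homogeneous $0\ne a\in H'$, there is a homogeneous $a'\in H'$ such that $aa'$ is nonzero and has the top degree of $H'$.

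The Serre spectral sequence of the path fibration is a spectral sequence of right $H$-modules, with $E^2=H_*(X)\otimes H$. No differential enters column $\nu$. Suppose that $\zeta\otimes a\ne0$ survives to $E^r$, with $a$ homogeneous. For $r=2$ we may take $a=1$.

The class $d^r(\zeta\otimes a)$ is represented by a finite sum $\sum\zeta_i\otimes b_i$ with $\deg b_i>\deg a$. Take $H'$ containing $a$ and the $b_i$, and choose $a'$ as above. Then $b_ia'=0$ for degree reasons. So the nonzero class $\zeta\otimes aa'$ survives to $E^{r+1}$.

After finitely many steps we obtain a nonzero class in column $\nu$ of $E^\infty$. This contradicts the contractibility of the path space. ∎

The use of minimax values of products below goes back to Schwarz [Sc].

**Lemma 9.** Let $F$ be complete and non-contractible, with universal cover $\pi:X\to F$. There are functions $c_k:X\times X\to[0,\infty)$, $k\ge1$, each $1$-Lipschitz in each variable, such that for every $x,y\in X$,
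$$c_k(x,y)\in\Lambda(\pi x,\pi y),\qquad\sup_k|c_k(x,y)-k|<\infty.$$

*Proof.* Fix $o\in X$. By the Lipschitz property, the last assertion needs checking only at $(o,o)$.

If $X$ is contractible, then $\pi_1F$ is nontrivial and torsion-free. For a nontrivial deck transformation $\psi$, consider the functions $\operatorname{dist}(x,\psi^jy)$, $j\ge0$. Their values at $(o,o)$ start at $0$, tend to infinity, and have bounded increments. We can therefore select the $c_k$ among them.

Otherwise use Lemma 8. As $X$ is simply connected, concatenation canonically identifies $H$ with the homology of the space of paths from $x$ to $y$. For homogeneous $a\ne0$ put
$$c_a(x,y)=\inf\{t:a\text{ comes from }\Omega_t(x,y)\}.$$
This is the length of a geodesic from $x$ to $y$, by (M2). Concatenation shows that it is $1$-Lipschitz in each variable, and that
$$c_{aa'}(o,o)\le c_a(o,o)+c_{a'}(o,o)\quad\text{whenever }aa'\ne0.$$
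By (M1), $c_a(o,o)\to\infty$ as $\deg a\to\infty$.

Lemma 8 gives arbitrarily long nonzero words in finitely many homogeneous elements of positive degree. Along the prefixes of such a word, $c_a(o,o)$ starts at $0$ and increases by at most a fixed $C$ at each step. So each interval $[k,k+C]$ contains some $c_a(o,o)$. Take the corresponding function as $c_k$. ∎

For a single sequence, countability statements like the next one go back to Amice [A] and Kahane [K]. Here one exceptional set must serve all pairs of points.

**Lemma 10.** Let $F$ be complete and non-contractible, and let $P>0$. For all but countably many $\lambda>0$, the sets $\lambda\big(\Lambda(x,y)\cap[N,\infty)\big)$ are dense modulo $P$, simultaneously for all $x,y,N$.

*Proof.* First fix a pair in $X\times X$, and let $\ell_k$ be the value of $c_k$ there. The function $\chi=\sum_k\mathbf 1_{[\ell_k,\ell_k+1]}$ is bounded. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$, and consider the positive semidefinite form
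$$\langle\phi_1,\phi_2\rangle=\lim_{\mathcal U}\frac1N\int_0^N\phi_1\overline{\phi_2}.$$
The functions $e_\xi(t)=e^{2\pi i\xi t}$, $\xi\in\mathbb R$, are orthonormal. By Bessel's inequality,
$$\langle e_\xi,\chi\rangle=\Big(\int_0^1e_\xi\Big)\lim_{\mathcal U}\frac1N\sum_{k\le N}e_\xi(\ell_k)$$
vanishes for all but countably many $\xi$. So the last limit vanishes outside a countable set $Z$.

Suppose that $j\lambda/P\notin Z$ for every integer $j\ne0$. Then the empirical measures of $\lambda\ell_k$ on $\mathbb R/P\mathbb Z$ converge along $\mathcal U$ to Haar measure. Hence every tail of this sequence is dense.

Discard the exceptional $\lambda$ for a countable dense set of pairs in $X\times X$. The functions $c_k$ have a common Lipschitz constant, so density of the tails passes to every pair. ∎

### 4.3 Proof of Theorem 1

**(a)** We may assume that $\beta$ is dominant. For $c$ near $\beta$ we have $W<W(c)$ on $(\alpha,c)$. A solution through $c$ cannot turn to the left of $c$, so
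$$S(c,c)=\{2T_E(c,z_+(E)):W(c)<E<h\}.$$
By (3), $\operatorname{diam}F\le\sup S(c,c)$. Now let $c\to\beta$.

**(b)** Suppose $\operatorname{diam}F\le\Delta(f)$, and let $x\ne y$. The set $\Lambda(x,y)$ contains $\operatorname{dist}(x,y)$, and it is unbounded by Lemma 9. By Lemma 5 and reflection, it suffices to check (3) for right pairs.

If $\beta$ is dominant, then $\operatorname{dist}(x,y)\in S$ by Lemma 6(a). Otherwise $S$ contains a half-line, by Lemma 6(b) or 6(d).

**(c)** Necessity is (a). For sufficiency, discard the scales excluded by Lemma 10 for the periods of the isochronous ends. There are at most two such periods. The argument for (b) applies to the rescaled fibre, except in the second alternative of Lemma 6(b). In that case $S\supset\bigcup_{k\ge0}(K+kP)$, and Lemma 10 shows that $\lambda\Lambda(x,y)$ meets this set. ∎

## 5. The gap theorem

A long gap in $\Lambda(x,y)$ makes the homology of a length sublevel into a local system. We glue its top-degree classes as in the usual construction of a fundamental class, and obtain a nonzero homology class in a contractible space. This is a length-controlled form of Serre's argument. A loss of $2d$ per dimension also occurs in the filling arguments of [R, NR2].

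*Proof of Theorem 3.* Suppose that $\Lambda(x,y)$ misses $(L_0,L_0+2nd]$, where $L_0\ge0$. Then $L_0\ge\operatorname{dist}(x,y)$. Since $\Lambda(x,y)$ is closed, it also misses an interval
$$G=[L,L+2nd+\eta],\qquad L>\operatorname{dist}(x,y),\quad\eta>0.$$

Let $X$ be the universal cover of $F$, let $o$ be a lift of $x$, and let $Y$ be the set of lifts of $y$. The function $\varphi=\operatorname{dist}(\cdot,Y)$ is $1$-Lipschitz and at most $d$. No geodesic from $o$ to a point of $Y$ has length in $G$.

If $X$ is noncompact, it has a point at distance $L+d$ from $o$. A nearest point of $Y$ then has distance from $o$ in $[L,L+2d]$, a contradiction. So $X$ is closed and simply connected, and $n\ge2$.

Use homology with $\mathbb Z/2$ coefficients. For $w\in Y$, (M2) identifies all the groups $H_*(\Omega_t(o,w))$, $t\in G$, by inclusion. Call this graded space $V(w)$. By (M1), it vanishes in large degrees.

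**Step 1: a cover.** Choose $\varepsilon>0$ smaller than the injectivity radius of $F$, with
$$\big(2(n+1)^2+4\big)\varepsilon<\eta.$$
Cover $X$ by finitely many compact sets $C_i$, each contained in an open ball $U_i=B(v_i,\varepsilon)$. Colour them with $0,\dots,n$ so that sets of the same colour are disjoint. For example, take a fine triangulation and the closed stars, in its second barycentric subdivision, of the barycentres of its simplices, coloured by dimension.

Let $w_i\in Y$ be nearest to $v_i$, and put $\delta_i=\varphi(v_i)+\varepsilon\le d+\varepsilon$. For $v\in U_i$, let $\sigma_i(v)$ run radially from $v$ to $v_i$, and then along a fixed minimizing geodesic to $w_i$. This path depends continuously on $v$, and
$$\ell(\sigma_i(v))<\delta_i,\qquad\varphi(v)<\delta_i<\varphi(v)+2\varepsilon.\tag{8}$$
A bar will denote reversal of a path.

**Step 2: compatible classes.** For $v\in U_i\cap U_j$, concatenation with $\overline{\sigma_i(v)}\,\sigma_j(v)$ induces a map
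$$\Theta_{ji}(v):V(w_i)\to V(w_j),$$
which is locally constant in $v$.

Since $n\ge2$, we have $L+4(d+\varepsilon)\in G$. So two successive concatenations can be computed within the gap. Cancelling a path followed by its reverse does not increase length. Hence $\Theta_{ii}=\mathrm{id}$ and $\Theta_{kj}\Theta_{ji}=\Theta_{ki}$ on overlaps.

These maps define a local system of graded vector spaces on $X$. It is trivial because $X$ is simply connected.

Let $w_*\in Y$ be nearest to $o$, and choose $i_*$ with $w_*\in C_{i_*}$. Distinct points of $Y$ are more than $2\varepsilon$ apart. Therefore $w_{i_*}=w_*$ and $\delta_{i_*}<2\varepsilon$. Also $V(w_*)\ne0$, because $L>\operatorname{dist}(x,y)$.

Thus all the $V(w_i)$ have the same top nonzero degree $q\ge0$. By triviality of the local system, there are classes
$$0\ne a_i\in V_q(w_i)\quad\text{with}\quad\Theta_{ji}(v)a_i=a_j\ \text{ for all }v\in U_i\cap U_j.\tag{9}$$

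**Step 3: local classes.** Let $e$ denote the endpoint map. For a set $\mathcal P$ of paths starting at $o$, and a compact set $C\subset X$, write
$$H(\mathcal P\,|\,C)=H_{n+q}(\mathcal P,\mathcal P\setminus e^{-1}C).$$
By excision, this group depends only on the paths ending in a neighbourhood of $C$.

For compact $C\subset U_i$, the groups $H_j(U_i,U_i\setminus C)$ vanish for $j>n$. A class in degree $n$ is determined by its restrictions to the points of $C$, and there is a class $[C]$ restricting to the generator at each point [H, Lemma 3.27]. For $t\in G$, the Künneth formula therefore gives
$$H_{n+q}\big((U_i,U_i\setminus C)\times\Omega_t(o,w_i)\big)=H_n(U_i,U_i\setminus C)\otimes V_q(w_i).\tag{10}$$
An element of (10) vanishes if its restriction to every point of $C$ vanishes.

For $0\le k\le n$, define increasing sets of paths from $o$, and levels in $G$, by
$$\mathcal P_k=\{\gamma:\ell(\gamma)<L+(2k+1)\varphi(e\gamma)+2(k+1)^2\varepsilon\},\qquad L_{i,k}=L+2k\delta_i+2k^2\varepsilon.$$
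Consider the maps
$$\iota_i(v,\gamma)=\gamma\,\overline{\sigma_i(v)},\qquad\rho_i(\gamma)=\big(e\gamma,\ \gamma\,\sigma_i(e\gamma)\big).$$
By (8), they restrict to
$$\mathcal P_{k-1}\cap e^{-1}U_i\ \xrightarrow{\ \rho_i\ }\ U_i\times\Omega_{L_{i,k}}(o,w_i)\ \xrightarrow{\ \iota_i\ }\ \mathcal P_k\cap e^{-1}U_i.\tag{11}$$
The first arrow is defined for $k\ge1$, and the second for $k\ge0$. Cancelling the backtracking gives a homotopy from their composite to the inclusion. This homotopy fixes endpoints and stays in $\mathcal P_k$. Set
$$s_i=(\iota_i)_*([C_i]\times a_i)\in H(\mathcal P_0\,|\,C_i).$$

**Step 4: gluing.** Let $D_k$ be the union of the $C_i$ of colour at most $k$. We construct $\mu_k\in H(\mathcal P_k\,|\,D_k)$ whose restriction to each of these $C_i$ is the image of $s_i$. For $k=0$ this is possible because the sets are disjoint.

Suppose that $\mu_{k-1}$ is given. For $C_j$ of colour $k$, put $C=D_{k-1}\cap C_j$ and
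$$\xi=\mu_{k-1}|_C-s_j|_C\in H(\mathcal P_{k-1}\,|\,C).$$
Any $v\in C$ lies in some $C_i$ of smaller colour. Over a small ball about $v$, the map $\rho_j\iota_i$ is fibrewise homotopic to concatenation with the fixed path $\overline{\sigma_i(v)}\,\sigma_j(v)$. The same holds with $i$ replaced by $j$. By (9),
$$(\rho_j)_*\xi\,|_v=[v]\times\big(\Theta_{ji}(v)a_i-a_j\big)=0.$$
So $(\rho_j)_*\xi=0$ by (10). By (11), the image of $\xi$ in $H(\mathcal P_k\,|\,C)$ is zero.

The sets of colour $k$ are disjoint, so their classes $s_j$ define one class over their union $D'$. We have shown that in $\mathcal P_k$ this class agrees with $\mu_{k-1}$ over $D_{k-1}\cap D'$. The exact Mayer–Vietoris sequence
$$H(\mathcal P_k|D_k)\to H(\mathcal P_k|D_{k-1})\oplus H(\mathcal P_k|D')\to H(\mathcal P_k|D_{k-1}\cap D')$$
now yields $\mu_k$. Since $D_n=X$, we obtain an absolute class $\mu_n\in H_{n+q}(\mathcal P_n)$.

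**Step 5: the contradiction.** As $\varphi\le d$, the space $\mathcal P_n$ is contained in
$$\mathcal Q=\{\gamma:\gamma(0)=o,\ \ \ell(\gamma)-\varphi(e\gamma)<L+2nd+2(n+1)^2\varepsilon\}.$$
The function $s\mapsto\ell(\gamma|_{[0,s]})-\varphi(\gamma(s))$ is nondecreasing, because $\varphi$ is $1$-Lipschitz. Shrinking paths to their initial point therefore contracts $\mathcal Q$. So the image of $\mu_n$ in $H_{n+q}(\mathcal Q)$ is zero.

Restricting to $w_*$, we see that $s_{i_*}|_{w_*}$ vanishes in $H(\mathcal Q\,|\,\{w_*\})$.

On $U_{i_*}$ we have $\varphi<\delta_{i_*}<2\varepsilon$. Hence $\rho_{i_*}$ maps $\mathcal Q\cap e^{-1}U_{i_*}$ into $U_{i_*}\times\Omega_t(o,w_*)$, where
$$t=L+2nd+\big(2(n+1)^2+4\big)\varepsilon\in G.$$
It sends $s_{i_*}|_{w_*}$ to $[w_*]\times a_{i_*}$, which is nonzero by (9) and (10). This contradiction proves the theorem. ∎

*Proof of Corollary 4.* Let the points be $(u_0,x)$ and $(u_1,y)$, with $u_0\le u_1$. By Lemmas 5 and 6(d), $S(u_0,u_1)$ contains a half-line. So every sufficiently large element of $\Lambda(x,y)$ is the projected length of a connecting geodesic.

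A causal geodesic has $E\ge0$ in (2). It is therefore monotone, with projected length at most $T_0(u_0,u_1)$. So all sufficiently long connecting geodesics are spacelike. Lemma 9 gives infinitely many of them, and Theorem 3 gives the stated count. ∎
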